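\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\F}{\mathbb F}
\newcommand{\HH}{\mathbb H}
\newcommand{\E}{\mathbb E}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\var}{\operatorname{vars}}
\newcommand{\Enc}{\operatorname{Enc}}

\title{Approximating Feedback Arc Set Is Essentially\\ as Hard as Solving It Exactly}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the time needed to approximate minimum feedback arc set and minimum directed feedback vertex set within a constant factor. Both tasks are at least as hard as unique games. Unique games have a subexponential time algorithm, and it was open whether these two problems do as well. We prove the following for all $\epsilon,\gamma>0$.
\begin{itemize}
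\item A 3CNF formula with $N$ clauses can be turned in polynomial time into a digraph with $O(N^{1+\gamma})$ vertices and arcs. Deleting an $\epsilon$ fraction of the vertices makes the digraph acyclic if the formula is satisfiable, and a $1-\epsilon$ fraction must be deleted otherwise.
\item A constant factor approximation for either problem in time $2^{O(n^\beta)}$ would solve 3SAT in time $2^{O(N^{\beta+\gamma})}$.
\end{itemize}
So every constant factor requires time $2^{n^{1-o(1)}}$ if 3SAT requires time $2^{N^{1-o(1)}}$.
\end{abstract}

\section{Introduction}

For a digraph $G=(V,E)$ with $n=|V|$, a feedback arc set is a set of arcs that meets every directed cycle, and a feedback vertex set is a set of vertices that does so. We write FAS and DFVS for the two minimization problems. Both have $O(\log n\log\log n)$-approximation algorithms, by Seymour~\cite{seymour} and Even, Naor, Schieber and Sudan~\cite{enss}. Guruswami et al.~\cite{ghmrc} ruled out every constant factor under the unique games conjecture, and Svensson~\cite{svensson} gave a simpler proof with a stronger gap. Recent preprints of OpenAI prove the conjecture~\cite{oai-ug} and the NP-hardness of every constant factor for DFVS~\cite{oai-dfvs}.

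These results leave the actual running time open. They exclude time $2^{n^\beta}$ only for a $\beta$ that depends on the degree of the reduction, and this degree may grow with the approximation factor. For unique games the loss is real: Arora, Barak and Steurer~\cite{abs} gave an algorithm that runs in time $2^{n^{\beta}}$, where $\beta$ tends to zero with the completeness error. They raised the question of whether the problems that are hard under the conjecture have such algorithms too; see also~\cite{brs,mt}. For FAS and DFVS, the question is whether for every $\beta>0$ some constant factor can be achieved in time $2^{n^\beta}$.

On the algorithmic side, Bentert, Fomin, Inamdar and Saurabh~\cite{bfis} gave a $(1+\epsilon)$-approximation for FAS in time $(2-\delta_\epsilon)^n$. On the hardness side, H\aa stad's reduction~\cite{hastad} and the PCP of Moshkovitz and Raz~\cite{mr-pcp} give a nearly exponential lower bound for vertex cover, and hence for FAS and DFVS, for factors below $7/6$. To our knowledge, no bound $2^{n^\beta}$ with a fixed $\beta>0$ was known to hold for all constant factors for either problem.

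\subsection{Main Results}

We obtain a gap of the same form as in~\cite{svensson} by a reduction of almost linear size.

\begin{theorem}\label{thm:main}
Fix an integer $k\ge2$ and $\epsilon,\gamma\in(0,1)$. There is a deterministic polynomial time algorithm that maps a 3CNF formula $\varphi$ with $N$ clauses to an unweighted loopless digraph $G=(V,E)$ with $|V|+|E|=O(N^{1+\gamma})$, such that the following hold.
\begin{enumerate}
\item If $\varphi$ is satisfiable, then $G$ has a feedback vertex set of size at most $(1/k+\epsilon)|V|$.
\item If $\varphi$ is unsatisfiable, then every set of at least $\epsilon|V|$ vertices contains a directed cycle of length at most $k$.
\end{enumerate}
\end{theorem}

Define the \emph{exponent} of a task as the infimum of the $\beta>0$ for which inputs of size $s$ can be handled in time $2^{O(s^\beta)}$. The size of a formula is its number of clauses, and the size of a digraph is $|V|+|E|$.

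\begin{theorem}\label{thm:time}
For every constant $C\ge1$, approximating FAS within factor $C$, approximating DFVS within factor $C$, and solving 3SAT all have the same exponent.
\end{theorem}

Theorem~\ref{thm:time} is unconditional, and $C=1$ is the exact problem. It answers the question above in the negative, unless 3SAT can be solved in time $2^{O(N^\beta)}$ for every $\beta>0$. If 3SAT has exponent one, then no constant factor can be achieved in time $2^{n^{1-\gamma}}$ for any $\gamma>0$.

\subsection{Techniques}

A vertex of our digraph consists of $m$ nested windows into a proof, with a table of vectors in $\mathbb R^k$ for each window. A correct proof selects one vector from each table, and we color the vertex by the largest coordinate of their sum. Arcs shift the coordinates cyclically, in the spirit of~\cite{svensson}. If there is a large acyclic set, then the distance to it is a Lipschitz function of large variance, and we read labels for the windows from its gradient. We do not claim this last idea as new. As we recall it, decoding the gradient of a distance function on sums of random tables is the approach of OpenAI's hardness proof for vertex cover~\cite{oai-vc}. We prove the version that we need in Lemma~\ref{l:var}.

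The main difficulty is the size. The usual way to make decoded labels independent of their context is to fix the context and keep a hard instance in the remaining coordinates. This needs a product of many copies of the instance. When the size is $N^{1+\gamma}$, fixing one window leaves only a small part of the instance, which may well be satisfiable.

We use instead that the decoded labels are stable under \emph{every} replacement of one window. Consider the set of contexts in which a given label is decoded. If its vertex boundary is small, then a random walk stays inside it with noticeable probability. The walk also mixes quickly, so the set cannot be tiny. (Staying probabilities are compared with mixing bounds in this way in the study of small sparse cuts~\cite{abs,kl,ot}.) Hence most decoded labels come from short lists that do not depend on the context. To get the mixing with few random bits, we take the windows to be nested subgrids $p+\Lambda^r$ of $\F^r$. A whole chain of them is described by one point and a number of field elements that does not depend on $r$.

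\section{Reduction to Feedback Sets}\label{s:red}

We first define window systems and state the theorem about them that is proved in Section~\ref{s:win}. We then describe the digraph, bound its minimum feedback vertex set from above and from below, and deduce the main results.

\subsection{Window Systems}

A \emph{window} $W$ comes with a finite set $\var(W)$ of Boolean variables and a set of \emph{admissible} assignments to them. A \emph{flag} is a sequence $X=(X_1,\dots,X_m)$ of windows with $\var(X_1)\subseteq\dots\subseteq\var(X_m)$. A \emph{labeling} of $X$ is an admissible assignment $y$ of $X_m$, and $y_j$ denotes its restriction to $\var(X_j)$. A \emph{window system} is a multiset of flags, with the uniform distribution. Two of its flags are \emph{adjacent} if they differ in at most one window.

A \emph{weighting} gives to each flag $X$ and each $j\in[m]$ a nonnegative vector $h^X_j$, indexed by $\{0,1\}^{\var(X_j)}$, with $\|h_j^X\|_2\le1$. It is \emph{$\theta$-stable} if
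\begin{equation}\label{e:stable}
\sum_{i\ne j}\|h_i^X-h_i^{X'}\|_2^2\le \frac8\theta
\quad\text{whenever $X$ and $X'$ agree outside window $j$.}
\end{equation}
A flag $X$ is \emph{$\theta$-decoded} if it has a labeling $y$ with $\frac1m\sum_j h_j^X(y_j)^2\ge\theta^2$.

\begin{theorem}\label{t:win}
Fix $\theta,\gamma\in(0,1)$ and $m\ge36/\theta^3$. From a 3CNF formula $\varphi$ with $N$ clauses, one can construct in polynomial time a window system with $O(1)$ variables in each window, such that the following hold.
\begin{enumerate}
\item If $\varphi$ is satisfiable, then some assignment to all the variables is admissible in every window.
\item If $\varphi$ is unsatisfiable, then under every $\theta$-stable weighting at most a $\theta$ fraction of the flags are $\theta$-decoded.
\item Counted with multiplicity, $O(N^{1+\gamma})$ pairs of flags are joined by a sequence of at most $m$ adjacencies.
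\end{enumerate}
\end{theorem}

\subsection{The Digraph}

We may assume that $\epsilon$ is rational. Set $\eta=\epsilon/(2k^2)$ and $\theta=\epsilon^2\eta^2/(200k)$. Let $m\ge36/\theta^3$ be a sufficiently large square, and take the system of Theorem~\ref{t:win}.

A \emph{table} for a flag $X$ is an array $u(j,\beta,c)$, indexed by $j\in[m]$, $\beta\in\{0,1\}^{\var(X_j)}$ and $c\in\mathbb Z_k$. Each entry is the midpoint of one of the $m$ equal subintervals of $[-1,1]$. The entries with a given $j$ form \emph{block} $j$. For any real array of this shape, put
\[
u[y]_c=\frac1{\sqrt m}\sum_{j=1}^m u(j,y_j,c),
\qquad \|u\|_X=\max_{y,c}|u[y]_c|,
\]
where $y$ ranges over the labelings of $X$, and an empty maximum is zero.

Let $\Omega$ be the set of pairs $(X,u)$. We sample from it by choosing a random flag and then a uniform table. Let $d$ be the shortest path distance on $\Omega$ given by two kinds of moves:
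\begin{itemize}
\item from $(X,u)$ to $(X,u')$, at cost $\|u-u'\|_X$;
\item from $(X,u)$ to $(X',u')$, at cost $2/\sqrt m$, if for some $j$ they agree outside window $j$ and block $j$.
\end{itemize}
The shift $\tau$, which moves each entry from index $c$ to index $c+1$, preserves both $d$ and the distribution. Write $\omega\to\omega'$ if $d(\tau\omega,\omega')\le2\eta$.

The vertices of $G$ are copies of the elements of $\Omega$. Each element gets a number of copies that is proportional to its probability and is at least $2/\epsilon$. As a flag has $O(1)$ tables, $O(1)$ vertices for each occurrence of a flag suffice. There is an arc from a copy of $\omega$ to each other vertex that is a copy of some $\omega'$ with $\omega\to\omega'$.

\subsection{Upper Bound}

\begin{lemma}\label{l:yes}
If $\varphi$ is satisfiable, then $G$ has a feedback vertex set of size at most $(1/k+\epsilon)|V|$.
\end{lemma}
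\begin{proof}
Let $y^*$ be admissible in every window, and set $F(X,u)=u[y^*]\in\mathbb R^k$. A move changes $F$ in the maximum norm by at most its cost, and $F(\tau\omega)$ is the cyclic shift of $F(\omega)$. Give $\omega$ the color $c$ if $F(\omega)_c$ exceeds every other coordinate by more than $4\eta$. If $\omega$ has color $c$ and $\omega\to\omega'$, then the unique largest coordinate of $F(\omega')$ is $c+1$. So a cycle of colored vertices uses every color. The uncolored vertices and the smallest color class therefore form a feedback vertex set.

For $c\ne c'$, the difference $F_c-F_{c'}$ is a sum of $2m$ independent table entries, with signs, divided by $\sqrt m$. As $m$ grows it tends to a normal variable of variance $2/3$, whose density is below $1/2$. For large $m$, the uncolored fraction is thus at most $\binom k2\cdot4\eta\le\epsilon$.
\end{proof}

\subsection{Lower Bound}

We show that Lipschitz functions are nearly constant on the tables of a typical flag.

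\begin{lemma}\label{l:var}
If $\varphi$ is unsatisfiable, then $\E_X\Var_u f(X,u)\le7\theta$ for every $f:\Omega\to\mathbb R$ that is $1$-Lipschitz with respect to $d$.
\end{lemma}
\begin{proof}
Extend $f(X,\cdot)$ to all real arrays by $\Phi_X(v)=\min_u(f(X,u)+\|v-u\|_X)$. This function is $1$-Lipschitz for $\|\cdot\|_X$. Let $g$ be an array of independent standard Gaussians, and put $\Psi_X(g)=\Phi_X(\chi(g))$, where $\chi(x)=\operatorname{erf}(x/\sqrt2)$ is applied to each entry. The entries of $\chi(g)$ are uniform in $[-1,1]$, and $0\le\chi'\le1$. Rounding $\chi(g)$ gives a uniform table and changes $\Phi_X$ by at most $1/\sqrt m$. Hence
\begin{equation}\label{e:round}
\Var_u f(X,u)\le2\Var\Psi_X+2/m .
\end{equation}
For the same reason, if $(X,g)$ and $(X',g')$ agree outside window $j$ and block $j$, then
\begin{equation}\label{e:swap}
|\Psi_X(g)-\Psi_{X'}(g')|\le4/\sqrt m .
\end{equation}
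By the chain rule, for almost every $g$ and every array $v$,
\begin{equation}\label{e:grad}
|\langle\nabla\Psi_X(g),v\rangle|\le\max_{y,c}\frac1{\sqrt m}\sum_j|v(j,y_j,c)| .
\end{equation}
So $\nabla\Psi_X$ has Euclidean norm at most $1/\sqrt m$ in each block, and at most $1$ in total.

Let $P\Psi(g)=\E_{z}\Psi(e^{-\theta}g+\sqrt{1-e^{-2\theta}}\,z)$ be the Gaussian noise operator, and define
\[
h_j^X(\beta)=\Big(m\sum_c\big(\nabla P\Psi_X(g)\big)(j,\beta,c)^2\Big)^{1/2}.
\]
Here we draw one independent Gaussian block for each index $j$ and each window, and a flag uses the blocks of its own windows. Since $\nabla P\Psi=e^{-\theta}P\nabla\Psi$, we have $\|h_j^X\|_2\le1$.

We claim that this weighting is $\theta$-stable for every outcome of the blocks. Let $X$ and $X'$ agree outside window $j$. Apply the noise only to block $j$ of $\Psi_X$ and of $\Psi_{X'}$, at the values drawn for that block, and let $\Delta$ be the difference, viewed as a function of the other blocks. By \eqref{e:swap}, $|\Delta|\le4/\sqrt m$. Gaussian integration by parts gives
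\[
\nabla P\Delta(g)=(e^{2\theta}-1)^{-1/2}\,
\E_z\big[z\,\Delta(e^{-\theta}g+\sqrt{1-e^{-2\theta}}\,z)\big].
\]
Therefore $m\|\nabla P\Delta\|_2^2\le16/(e^{2\theta}-1)\le8/\theta$. Outside block $j$ we have $\nabla P\Psi_X-\nabla P\Psi_{X'}=\nabla P\Delta$, so \eqref{e:stable} follows from the triangle inequality.

By \eqref{e:grad} and Cauchy--Schwarz, $\langle\nabla\Psi_X,\nabla P\Psi_X\rangle$ is at most $1$, and it is at most $\theta$ unless $X$ is $\theta$-decoded. By Theorem~\ref{t:win}(2), its expectation over $X$ and $g$ is at most $2\theta$. Let $w_i$ be the squared norm of the degree $i$ part of the Hermite expansion of $\Psi_X$. As $1\le ie^{-i\theta}+i\theta$ for $i\ge1$,
\[
\Var\Psi_X\le\sum_{i\ge1}(ie^{-i\theta}+i\theta)w_i
=\E\langle\nabla\Psi_X,\nabla P\Psi_X\rangle+\theta\,\E\|\nabla\Psi_X\|_2^2 .
\]
So $\E_X\Var\Psi_X\le3\theta$, and \eqref{e:round} gives the lemma.
\end{proof}

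\begin{lemma}\label{l:no}
If $\varphi$ is unsatisfiable, then every $S\subseteq V$ with $|S|\ge\epsilon|V|$ contains a directed cycle of length at most $k$.
\end{lemma}
\begin{proof}
Call $\omega$ \emph{looped} if $\omega\to\omega$. Two copies of a looped element form a cycle of length two, so assume that $S$ has at most one copy of each. These copies are at most an $\epsilon/2$ fraction of $V$. Hence the set $I$ of unlooped elements with a copy in $S$ has probability at least $\epsilon/2$.

Apply Lemma~\ref{l:var} to $f=\min\{d(\cdot,I),\eta\}$. At least an $\epsilon/4$ fraction of the flags $X$ satisfy $\Pr_u[(X,u)\in I]\ge\epsilon/4$, and one of them has $\Var_uf\le28\theta/\epsilon$. Since $\Var f\ge\eta^2\Pr[f=0]\Pr[f=\eta]$, for this flag
\[
\Pr_u[f=\eta]\le\frac{112\,\theta}{\epsilon^2\eta^2}<\frac1k .
\]
So there is a table $u$ such that, for every $c\in\mathbb Z_k$, some $\omega_c\in I$ is within distance $\eta$ of $\tau^c(X,u)$. Then $\omega_c\to\omega_{c+1}$ for all $c$. Consecutive elements are distinct because they are unlooped. This closed walk gives a cycle of length at most $k$ in $S$.
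\end{proof}

\subsection{Proof of Theorems~\ref{thm:main} and~\ref{thm:time}}

A path of length at most $2\eta$ has at most $m$ moves of the second kind. So $|V|+|E|=O(N^{1+\gamma})$ by Theorem~\ref{t:win}(3). The distances are rational and can be computed in polynomial time. With Lemmas~\ref{l:yes} and~\ref{l:no}, this proves Theorem~\ref{thm:main}.

For Theorem~\ref{thm:time}, choose $k$ and $\epsilon$ with $C(1/k+\epsilon)<1-\epsilon$. A $C$-approximation for DFVS then decides $\varphi$. Since $\gamma$ is arbitrary, its exponent is at least that of 3SAT. For FAS, replace each vertex $v$ by an arc $v^-v^+$ and each arc $uv$ by $u^+v^-$. In a feedback arc set, $u^+v^-$ can be exchanged for $v^-v^+$. So the optimum is unchanged, and the size grows by a constant factor.

Conversely, take a digraph of size $s$. A feedback set of a given size is certified by the set itself and an $O(\log s)$-bit rank for each vertex. A circuit of size $O(s\log s)$ checks the certificate. So both problems can be solved exactly with polynomially many calls to 3SAT on $O(s\log s)$ clauses. \qed

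\section{Constructing Window Systems}\label{s:win}

We now prove Theorem~\ref{t:win}. We start from a test between planes and points, and encode its answers so that they can be checked with few queries. The windows are nested random samples of these checks. We show that a stable weighting gives short lists, and then turn the lists into answers that pass the test.

\subsection{Planes and Points}

Let $\HH\subseteq\F$ be finite fields. By a \emph{plane} in $\F^r$ we always mean an affine plane whose direction is spanned by two vectors of $\HH^r$. A \emph{pair} $(\pi,p)$ is a plane and a point on it. We use the following qualitative form of the list decoding theorem of Moshkovitz and Raz.

\begin{theorem}[Moshkovitz--Raz~\cite{mr-ldt}]\label{t:mr}
For every $\delta>0$ and $r\ge3$ there is $h$ such that the following holds when $|\HH|\ge h$ and $|\F|\ge hD$. Assign a polynomial of degree at most $D$ to each plane of $\F^r$, and let $f:\F^r\to\F$. Choose $z\in\F^r$ and $v_1,v_2\in\HH^r$ uniformly. Then there is a fixed list of at most $2/\delta$ polynomials $Q_i$ of degree at most $rD$ for which the following event has probability at most $2\delta$: the vectors $v_1,v_2$ are independent, the polynomial of $z+\F v_1+\F v_2$ equals $f(z)$ at $z$, and $f(z)\ne Q_i(z)$ for all $i$.
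\end{theorem}

\begin{lemma}\label{l:outer}
There is an absolute constant $c$ with the following property. For all $\sigma>0$ and $r\ge3$ there is a field $\HH$ of characteristic two such that, from $\varphi$, one can compute in polynomial time a field $\F\supseteq\HH$ with $|\F|^r=O(N)$, a number $S=O(|\F|^c)$, and a circuit $C_{\pi,p}$ for each pair in $\F^r$. Each circuit has an $S$-bit description and two $S$-bit inputs. If $\varphi$ is satisfiable, then there are strings $a_\pi,b_p$ with $C_{\pi,p}(a_\pi,b_p)=1$ for all pairs. Otherwise, any choice of strings satisfies less than a $\sigma$ fraction of the pairs.
\end{lemma}
\begin{proof}
Let $M$ be the least power of two with $M^r\ge3N$, and let $\Gamma$ be an additive subgroup of size $M$ in the field $\F$ chosen below. Place the literal occurrences at distinct points of $\Gamma^r$. Let the permutation $P_1$ of $\Gamma^r$ cycle through the occurrences of each variable, and let $P_2$ cycle through those of each clause. A satisfying assignment is a Boolean function $x$ on $\Gamma^r$ such that $x=x\circ P_1$, and such that $x,x\circ P_2,x\circ P_2^2$ satisfy each clause at its first point.

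Every permutation of $\Gamma^r$ is a product of $2r-1$ permutations that each change only one coordinate~\cite{benes}. Introduce an unknown function for the composition of $x$ with each partial product. We get $O(r)$ unknowns $x_\ell:\Gamma^r\to\F$ and $O(rM)$ conditions, including $x^2=x$. Each condition says that a polynomial of degree at most three, in at most three values $x_\ell(z+\xi e_i)$ with fixed $\xi\in\Gamma$, vanishes for all $z$ in a given subset of $\Gamma^r$.

Extend the unknowns and the indicators of these subsets to polynomials of individual degree below $M$. A condition holds exactly when its polynomial times its indicator can be written as $\sum_{i\le r} w_i(z)\prod_{\xi\in\Gamma}(z_i-\xi)$, and the $w_i$ can be taken of degree at most $4rM$. Add these $w_i$ as unknowns. Also add an unknown $x_{\ell,\xi,v}(z)$ standing for $x_\ell(z+\xi v)$, for all $\xi\in\Gamma$ and $v\in\HH^r$, where $x_{\ell,\xi,0}$ is $x_\ell$ itself. The system now consists of
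\begin{enumerate}
\item[(I)] identities that involve the unknowns only at the point $z$;
\item[(II)] the identities $x_{\ell,\xi,v+v'}(z)=x_{\ell,\xi,v}(z+\xi v')$.
\end{enumerate}
If $\varphi$ is satisfiable, there is a solution of degree at most $4rM$. Conversely, any solution gives a satisfying assignment on $\Gamma^r$.

There are $J=O(M)$ unknowns, where the constant depends on $r$ and $\HH$. Interpolate them as the restrictions of one polynomial on $\F^r\times\F$ to $J$ fixed values of the last coordinate. Its degree is at most $D=4rM+J$. Take $\HH$ large in terms of $\sigma$ and $r$, and then take $\F$ with $|\F|=O(M)$ and $|\F|/D$ above a large constant.

The string $a_\pi$ describes a polynomial of degree at most $D$ on $\pi\times\F$, and $b_p$ describes one on $\{p\}\times\F$. Call $a_\pi$ \emph{valid} if it satisfies (I) for all $z\in\pi$, and satisfies (II) for all $z\in\pi$ and all $v'\in\HH^r$ parallel to $\pi$. The circuit checks that $a_\pi$ is valid and restricts to $b_p$. The values of the indicators on $\pi$ are hardwired, so its size is $O(|\F|^c)$ for an absolute $c$. The claim for satisfiable $\varphi$ is immediate.

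Suppose that a $\sigma$ fraction of the pairs accept. We apply Theorem~\ref{t:mr} in $\F^{r+1}$ with $\delta=\sigma/8$. Put $f(p,w)=b_p(w)$. Give each plane that projects onto a plane $\pi$ the restriction of $a_\pi$, and give the other planes the zero polynomial. With probability at least $\sigma/2$, the random plane and point project onto an accepting pair. So for one polynomial $Q$ of the list, with probability at least $(\sigma/4)(\sigma/16)$ over $(\pi,p,w)$, the string $a_\pi$ is valid and agrees with $Q$ at $(p,w)$. By the Schwartz--Zippel lemma, $Q$ restricts to a valid $a_\pi$ on at least a $\sigma'=\sigma^2/128$ fraction of the planes.

The unknowns read from $Q$ thus satisfy (I) on a $\sigma'$ fraction of the points, and hence identically. For at least a $\sigma'/2$ fraction of the two-dimensional subspaces of $\HH^r$, they are valid on a $\sigma'/2$ fraction of the parallel planes. So (II) holds identically for every $v'$ in such a subspace. These subspaces span $\HH^r$, since a proper subspace contains at most a $1/|\HH|<\sigma'/2$ fraction of all two-dimensional subspaces. The set of $v'$ for which (II) holds for all $\ell,\xi,v$ is closed under addition, so it is all of $\HH^r$. Hence $\varphi$ is satisfiable.
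\end{proof}

We check the circuits with PCPs of proximity~\cite{bghsv,dr}. The theorem we use says that, for each constant $\delta>0$, every circuit has a nonadaptive verifier with logarithmic randomness and $O(1)$ queries to the input and a proof, constructible in polynomial time. A satisfying input has a proof that is always accepted. An input that is $\delta$-far from all satisfying inputs is accepted with probability at most $1/2$, whatever the proof. We need the queries to be the same for all pairs.

\begin{lemma}\label{l:inner}
There are absolute constants $t$ and $\delta_0>0$ such that the following can be constructed in time polynomial in $S$: a binary code $\Enc$ for $S$-bit strings with relative distance $4\delta_0$; a set $U$ of positions containing two disjoint copies $U_1,U_2$ of the coordinates of the code; and a set $R$ of seeds, each with a $t$-tuple of positions. The first position of a random seed is uniform in $U_1$, and the second is uniform in $U_2$. Each circuit $C$ as in Lemma~\ref{l:outer} gives, in polynomial time, a predicate on the positions of each seed, such that:
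\begin{enumerate}
\item if $C(a,b)=1$, then some $g\in\{0,1\}^U$ equal to $\Enc(a)$ on $U_1$ and to $\Enc(b)$ on $U_2$ satisfies all the predicates;
\item if $g$ satisfies more than half of the predicates, then it is $\delta_0$-close on $U_1$ and $U_2$ to $\Enc(a)$ and $\Enc(b)$, for some $a,b$ with $C(a,b)=1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take an explicit linear code of constant relative distance. Consider the single circuit that accepts the triples $(\Enc(a),\Enc(b),\Enc(C))$ with $C(a,b)=1$, and take its verifier with proximity $\delta_0/3$. Given $C$, substitute the bits of $\Enc(C)$ for the third part in the predicates. Add two dummy queries, uniform in $U_1$ and in $U_2$.
\end{proof}

Let $\mu$ be the distribution of a uniformly chosen entry of the tuple of a uniform seed. To \emph{promote} a position $q$ is to replace it by a seed drawn from this experiment conditioned on the entry being $q$. Promoting a $\mu$-random position gives a uniform seed.

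\subsection{Windows}

There is a variable $y(\pi,p,q)$ for each pair $(\pi,p)$ and each $q\in U$. For $q\in U_1$ we identify the variables with the same $\pi$ and $q$. For $q\in U_2$ we identify those with the same $p$ and $q$.

A flag is generated by a process with $T$ \emph{cells} and $T$ \emph{scalar cells}. They start empty and evolve independently in steps $j=1,\dots,m+3$, with rates $\rho_j\le1/4$.
\begin{itemize}
\item In every step, an empty cell receives a $\mu$-random position with probability $\rho_j$.
\item In steps $j\ge3$, an empty cell instead receives a uniform seed with a further probability $\rho_j$. A position held before the step is promoted with probability $\rho_j$.
\item In steps $j\ge2$, an empty scalar cell receives a uniform element of $\F$ with probability $\rho_j$.
\end{itemize}
Nothing else changes. Promoting a few positions at a time is in the tradition of the games of Feige and Kilian~\cite{fk} and of multilayered PCPs~\cite{dgkr}.

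Independently, choose a uniform pair $(\pi,p)$. Let $\Lambda_j\subseteq\F$ be the $\HH$-span of the scalars held after step $j$, and let $G_j=p+\Lambda_j^r$. Let $Y_j$ consist of $G_j$ and the contents of all cells of both kinds after step $j$.

The window $X_j$ is the following triple, which is determined by $Y_{j+3}$: the grid $G_{j+3}$, the set of seeds held, and the set of positions that are held or belong to a seed held. Its variables are the $y(\pi',p',q)$ with $p'$ in the grid, $\pi'\ni p'$, and $q$ among its positions. An assignment is admissible if, for each such pair $(\pi',p')$ and each seed held, it satisfies the predicate given by $C_{\pi',p'}$. The variable sets are nested, and each has at most $|\HH|^{Tr+2r}tT$ elements.

The constants are rational and are chosen in the following order.
\begin{enumerate}
\item Take $\lambda$ and $L$ from Lemma~\ref{l:pop} below, for length $m+3$, $b=4/\theta^2$ and error $\theta/8$.
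\item Set $\rho_{m+3}=1/4$, and $\rho_j=\lambda^2\rho_{j+1}/8$ for $2\le j\le m+2$.
\item Take $s_0$ sufficiently large, then $T$ sufficiently large, and set $\rho_1=s_0/T$.
\item Take $r$ sufficiently large, and apply Lemma~\ref{l:outer} with $\sigma=\frac\theta8\big(\frac\theta{64L}\big)^2$.
\end{enumerate}
It is important that $T$ depends only on $\theta$ and $m$, and not on $r$ or $\HH$.

\subsection{Short Lists}

Call a finite Markov chain $Z_1,\dots,Z_\ell$ \emph{$\lambda$-mixing} if, for each $j<\ell$ and conditioned on any value of $(Z_1,\dots,Z_{j-1})$, every function $f$ satisfies
\[
\Var\E[f(Z_j)\mid Z_{j+1}]\le\lambda^2\Var f(Z_j).
\]
Only outcomes of positive probability are considered. The next lemma rests on the fact that tiny sets of outcomes have large vertex expansion.

\begin{lemma}\label{l:pop}
For all $\ell_0,b\ge1$ and $\delta\in(0,1)$ there are $\lambda\in(0,1)$ and $L$ with the following property. Let $Z$ be a $\lambda$-mixing chain of length $\ell\le\ell_0$. Suppose that each outcome $z$ has sets of labels $H(z)$ and $H'(z)$, with $|H'(z)|\le b$, and that $H(z)\subseteq H'(z')$ whenever $z$ and $z'$ differ in at most one coordinate. Then the list
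\[
\mathcal L=\{\alpha:\Pr[\alpha\in H(Z)]\ge b/L\}
\]
has size at most $L$, and $\Pr[H(Z)\not\subseteq\mathcal L]\le\delta$.
\end{lemma}
\begin{proof}
Set $\kappa=\delta/(2b\ell_0)$, $L=2b/\kappa^{\ell_0}$, and take $\lambda\le\kappa^{\ell_0}/(2\ell_0)$. The size bound holds because $|H(z)|\le b$. Fix $\alpha\notin\mathcal L$, and let $W$ and $W'$ be the events $\alpha\in H(Z)$ and $\alpha\in H'(Z)$. We show that $\Pr[W]\le(\delta/b)\Pr[W']$. Summing over $\alpha$ then proves the lemma.

Suppose not. A \emph{$j$-line} is the set of outcomes with given values outside coordinate $j$. Starting from $W$, repeatedly delete the points of any line in which the remaining set has conditional probability in $(0,\kappa)$. Each line is used at most once, and each line that meets $W$ lies in $W'$. So the deleted probability is at most $\ell\kappa\Pr[W']<\Pr[W]$, and a nonempty set $W_0$ remains.

Let $f$ be the indicator of $W_0$, and let $E_j$ be the operator that averages over $j$-lines. Then $E_jf\ge\kappa f$ pointwise. This gives a lower bound on the probability that one sweep of resampling stays in $W_0$:
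\[
\langle f,E_1\cdots E_\ell f\rangle\ge\kappa^{\ell_0}\Pr[W_0].
\]
For an upper bound, let $f_j=\E[f\mid Z_1,\dots,Z_j]$. We have $E_\ell f_\ell=f_{\ell-1}$. For $j<\ell$, the Markov property gives $E_jf_j=\E[f_j\mid Z_1,\dots,Z_{j-1},Z_{j+1}]$, and so $\|E_jf_j-f_{j-1}\|_2\le\lambda\|f\|_2$. As the $E_j$ are contractions, $\|E_1\cdots E_\ell f-\E f\|_2\le\ell\lambda\|f\|_2$. Hence
\[
\langle f,E_1\cdots E_\ell f\rangle\le(\Pr[W_0]+\ell\lambda)\Pr[W_0]<\kappa^{\ell_0}\Pr[W_0],
\]
using $\Pr[W_0]<b/L=\kappa^{\ell_0}/2$. The two bounds contradict each other.
\end{proof}

Let $A$ be the contents of the cells after step 1, and let $B$ be the contents of all cells of both kinds after step 3. We use four \emph{anchors}. Each has a set of variables that it determines, and a sequence that is a Markov chain once the anchor is fixed.
\begin{center}
\begin{tabular}{cllc}
 & anchor & variables $y(\pi,p,q)$ with & chain\\ \hline
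1 & $(\pi,A)$ & $q\in A\cap U_1$ & $p,Y_2,\dots,Y_{m+3}$\\
2 & $(p,A)$ & $q\in A\cap U_2$ & $Y_2,\dots,Y_{m+3}$\\
3 & $(\pi,p,A)$ & $q\in A$ & $Y_2,\dots,Y_{m+3}$\\
4 & $(\pi,p,B)$ & $q$ in $B$ or in a seed of $B$ & $Y_4,\dots,Y_{m+3}$
\end{tabular}
\end{center}
All these variables lie in $\var(X_1)$. Changing one coordinate of a chain changes at most one window.

\begin{lemma}\label{l:mix}
Conditioned on its anchor, each of the four chains is $\lambda$-mixing.
\end{lemma}
\begin{proof}
Fix $j\ge2$, one cell of either kind, and its state $x_0$ after step $j-1$. Let $x_1$ and $x_2$ be its next two states. For $x\ne x_0$, let $\nu(x)$ be the probability of $x$ in the draw that leads directly from $x_0$ to a state of that type. Then
\[
\Pr[x_1=x_0,\ x_2=x]\ge\rho_{j+1}\nu(x)/2,\qquad
\Pr[x_1\ne x_0,\ x_2=x]\le2\rho_j\nu(x).
\]
The factor $2$ covers an empty cell that receives a position and is then promoted. Also, $x_2=x_0$ implies $x_1=x_0$. So $\Pr[x_1\ne x_0\mid x_2]\le4\rho_j/\rho_{j+1}=\lambda^2/2$.

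Take a function $f$ of $x_1$, shifted so that $f(x_0)=0$. By Cauchy--Schwarz, $\Var\E[f\mid x_2]\le(\lambda^2/2)\E f^2$, and $\Var f\ge\Pr[x_1=x_0]\,\E f^2\ge\E f^2/2$. So the maximal correlation of $x_1$ and $x_2$ is at most $\lambda$. This bound is preserved under independent products~\cite{wit}. Given the anchor and the earlier part of the chain, the cells determine $Y_j$ and $Y_{j+1}$. This proves the required inequality for $(Y_j,Y_{j+1})$.

It remains to treat $(p,Y_2)$ in the first chain. Identify $\pi$ with its direction space $\F v_1+\F v_2$, where $v_1,v_2\in\HH^r$, and expand $f(p)$ in additive characters. Conditioning on $Y_2$ keeps exactly the characters that are trivial on the intersection of this space with $\Lambda_2^r$. A nontrivial character is nontrivial on some $\F v_i$, and so it equals $1$ at $\xi v_i$ for half of the scalars $\xi$. It is therefore kept with probability at most $(1-\rho_2/2)^T\le\lambda^2$, for large $T$. Parseval's identity completes the proof.
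\end{proof}

\begin{lemma}\label{l:lists}
Fix a $\theta$-stable weighting. There are lists $\mathcal L_1(\pi,A)$, $\mathcal L_2(p,A)$, $\mathcal L_3(\pi,p,A)$ and $\mathcal L_4(\pi,p,B)$, each of at most $L$ assignments to the variables of its anchor, such that the following holds with probability at least $1-\theta/2$. Every labeling that makes the flag $\theta$-decoded has its four restrictions in the four lists. The lists do not change when the cells are permuted.
\end{lemma}
\begin{proof}
Fix an anchor. For an assignment $\alpha$ to its variables, put
\[
w_X(\alpha)=\Big(\frac1m\sum_j\ \sum_{\beta\text{ extending }\alpha}h_j^X(\beta)^2\Big)^{1/2}.
\]
Then $\sum_\alpha w_X(\alpha)^2\le1$. If $X'$ is adjacent to $X$ and has the same anchor, then \eqref{e:stable}, the bound $\|h_j^X\|_2\le1$ for the changed window, and the triangle inequality give
\[
w_{X'}(\alpha)\ge w_X(\alpha)-\sqrt{(8/\theta+1)/m}\ge w_X(\alpha)-\theta/2 .
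\]
Apply Lemma~\ref{l:pop} with $H=\{\alpha:w_X(\alpha)\ge\theta\}$ and $H'=\{\alpha:w_X(\alpha)\ge\theta/2\}$. The restriction of a decoding labeling lies in $H$. A union bound over the four anchors gives the probability. The last statement holds because the process and the windows are symmetric in the cells.
\end{proof}

\subsection{From Samples to Strings}

A labeling is chosen after the sampled positions are seen. We show that on a much smaller subsample it looks like a string chosen in advance. The proof is the entropy argument used in correlation rounding~\cite{brs,rt}.

\begin{lemma}\label{l:string}
For all $s$ and $\delta>0$, the following holds for all sufficiently large $s^+$, uniformly in $U$ and $\mu$. Let $Z_i=(q_i,\alpha_i)\in U\times\{0,1\}$, $i\le s^+$, be exchangeable. Suppose that the $q_i$ are independent with law $\mu$, and that $\alpha_i=\alpha_j$ whenever $q_i=q_j$. Then there is a random $g\in\{0,1\}^U$, independent of the $q_i$, such that $(q_i,g(q_i))_{i\le s}$ is within total variation distance $\delta$ of $(Z_i)_{i\le s}$.
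\end{lemma}
\begin{proof}
Entropies are in bits. As the $q_i$ are independent,
\[
\sum_{i>j}I(q_i;Z_{\le j})\le I(q_{>j};Z_{\le j})\le j,
\]
and so $I(q_{j+1};Z_{\le j})\le j/(s^+-j)$ by exchangeability. The numbers $e_j=H(Z_{j+1}\mid Z_{\le j})$ are nonincreasing, and they lie within $1$ of $H(\mu)$ for $j\le s^+/2$. Put $J=\lfloor\sqrt{s^+}\rfloor$. Then some $j<Js$ has $e_j-e_{j+s}\le2/J$.

Condition on $Z_{\le j}$, and let $\nu$ be the law of $Z_{j+1}$. The expected relative entropy of $(Z_{j+1},\dots,Z_{j+s})$ from $\nu^{\otimes s}$ is $\sum_{i<s}(e_j-e_{j+i})\le2s/J$. The expected relative entropy of the first marginal of $\nu$ from $\mu$ is at most $j/(s^+-j)$. Both tend to zero as $s^+$ grows. Let $\nu'$ have first marginal $\mu$ and the same law of $\alpha$ given $q$ as $\nu$, chosen arbitrarily where this is undefined. By Pinsker's inequality and exchangeability, $(Z_i)_{i\le s}$ is within $o(1)$ of the mixture of the laws $\nu'^{\otimes s}$.

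Given $\nu'$, draw the values $g(q)$ independently from $\nu'(\cdot\mid q)$. Use the first occurrence of each position to couple a sample of $\nu'^{\otimes s}$ with $(q_i,g(q_i))_{i\le s}$. They are equal unless the sample gives two values to one position. This has probability $o(1)$, since it never happens for $Z$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:win}}

Suppose that $\varphi$ is satisfiable. Take the strings $a_\pi,b_p$ of Lemma~\ref{l:outer}, and let $y(\pi,p,\cdot)$ be the string of Lemma~\ref{l:inner}(1). This respects the identifications and satisfies every predicate, which proves (1).

For (3), note that the history of a cell is determined by a uniform seed, an index in $[t]$, and a choice of times from a space of constant size. A scalar cell needs a field element and a time. So the process can be run from a uniform sample space, which gives the multiset of flags. For each $p$ it has $O(|\F|^{c'T})$ points, where $c'$ is an absolute constant. Adjacent flags share a grid, so their points $p$ differ by a vector in $\Lambda^r$, for some $\Lambda$ spanned over $\HH$ by at most $T$ scalars. There are $O(|\F|^T)$ such vectors. The number of pairs in (3) is therefore $O(|\F|^{r+(2c'+m)T})$. This is $O(N^{1+\gamma})$ once $r\ge(2c'+m)T/\gamma$.

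For (2), suppose that more than a $\theta$ fraction of the flags are $\theta$-decoded under some $\theta$-stable weighting. We show that $\varphi$ is satisfiable. Fix a decoding labeling $y$ for each decoded flag, and let $y$ be zero for the other flags. Let $\mathcal E$ be the event that the flag is decoded and the four restrictions of $y$ are in the lists of Lemma~\ref{l:lists}. Then $\Pr[\mathcal E]\ge\theta/2$. Put $\zeta=\theta/32$.

Let $s$ and $s^+$ be the numbers of cells that hold a position after steps 1 and 2. For large $s_0$ and $T$, with probability at least $1-\theta/4$ we have $s_0/2\le s\le2s_0$, and $s^+$ is large enough for Lemma~\ref{l:string} with error $\zeta$. Fix such values of $s$ and $s^+$ for which $\mathcal E$ has conditional probability at least $\theta/4$, and condition on them from now on. The pair $(\pi,p)$ is still uniform, and $A$ consists of $s$ independent samples from $\mu$. Call a pair \emph{good} if $\Pr[\mathcal E\mid\pi,p]\ge\theta/8$. At least a $\theta/8$ fraction of the pairs are good.

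\medskip\noindent\emph{A string for each good pair.}
Fix a good pair. For an assignment $\alpha$ to the positions of $A$, let $\psi(A,\alpha)$ be the probability, over $B$ given $A$, that some member of $\mathcal L_4(\pi,p,B)$ extends $\alpha$ and satisfies the predicates of $C_{\pi,p}$ for all seeds of $B$. Call $(A,\alpha)$ \emph{useful} if
\[
\alpha|_{U_1}\in\mathcal L_1(\pi,A),\qquad
\alpha|_{U_2}\in\mathcal L_2(p,A),\qquad
\psi(A,\alpha)\ge\frac{\theta}{16L}.
\]
This depends on $A$ only as a multiset. Write $y|_A$ for the restriction of $y(\pi,p,\cdot)$ to $A$. We have $\Pr[\mathcal E,\ y|_A=\alpha\mid A]\le\psi(A,\alpha)$, and the left side is zero unless $\alpha\in\mathcal L_3(\pi,p,A)$. So $(A,y|_A)$ is useful with probability at least $\theta/8-L\cdot\theta/(16L)=2\zeta$.

Given the contents of the cells after step 2, the cells of $A$ form a uniform $s$-subset of the occupied cells, independent of the flag. List the cells of $A$ in random order, followed by the other occupied cells in random order. The resulting sequence $(q_i,y(\pi,p,q_i))_{i\le s^+}$ is exchangeable, and the $q_i$ are independent with law $\mu$. By Lemma~\ref{l:string} and averaging, there is a fixed $g\in\{0,1\}^U$ with
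\begin{equation}\label{e:useful}
\Pr_A[(A,g|_A)\text{ is useful}]\ge\zeta .
\end{equation}

\medskip\noindent\emph{The string passes the verifier.}
Suppose that $g$ violates at least half of the predicates of $C_{\pi,p}$. Condition on $B$ and on which cells belong to $A$. For each cell of $A$ that was promoted in step 3, its original position is a uniform entry of its seed, independently of the other cells. If this seed is violated by $g$, then an assignment that satisfies it differs from $g$ on at least one of its $t$ entries. So a fixed assignment that satisfies the seeds of $B$ extends $g|_A$ with probability at most $(1-1/t)^K$, where $K$ is the number of cells of $A$ promoted to violated seeds. Each cell of $A$ is counted in $K$ independently, with probability at least $\rho_3/2$. A union bound over $\mathcal L_4$ gives
\[
\E_A\,\psi(A,g|_A)\le L\Big(1-\frac{\rho_3}{2t}\Big)^{s}.
\]
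By \eqref{e:useful} the left side is at least $\zeta\theta/(16L)$, which is impossible for large $s_0$. So, by Lemma~\ref{l:inner}(2), $g$ is $\delta_0$-close on $U_1$ and $U_2$ to $\Enc(a)$ and $\Enc(b)$, where $C_{\pi,p}(a,b)=1$.

\medskip\noindent\emph{Answers for planes and points.}
Call $a$ a \emph{candidate} for $\pi$ if some string on $U_1$ is $\delta_0$-close to $\Enc(a)$ and has its restriction to $A\cap U_1$ in $\mathcal L_1(\pi,A)$ with probability at least $\zeta$. This notion does not involve $p$. Define the candidates for $p$ in the same way, using $U_2$ and $\mathcal L_2$. By \eqref{e:useful}, the strings $a$ and $b$ found for a good pair are candidates for $\pi$ and $p$.

We claim that a plane or a point has at most $2L/\zeta$ candidates. The strings of two distinct candidates differ on a set of $\mu$-measure at least $2\delta_0/t$, so they have the same restriction with probability at most $(1-2\delta_0/t)^s$. Suppose that there are $J=\lfloor2L/\zeta\rfloor+1$ candidates. The number of them whose restriction is in the list is at most $L$ plus the number of pairs of them with equal restrictions. Taking expectations,
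\[
2L<J\zeta\le L+J^2(1-2\delta_0/t)^s,
\]
which is false for large $s_0$.

Now choose $a_\pi$ and $b_p$ independently and uniformly among the candidates, and arbitrarily if there are none. The expected fraction of accepting pairs is at least $\frac\theta8(\frac{\zeta}{2L})^2=\sigma$. By Lemma~\ref{l:outer}, $\varphi$ is satisfiable. \qed

\section{Concluding Remarks}

We showed that allowing a constant approximation factor does not lower the exponent of FAS or DFVS. The constants in the reduction grow very quickly with the factor, and we do not obtain a useful tradeoff for factors such as $\log\log n$. We also do not know whether the size $N^{1+\gamma}$ can be made linear.

The proof uses \eqref{e:stable} for every pair of adjacent flags, and not only for most pairs. This is available because a single surviving cycle is already a violation. In unique games a small fraction of the constraints may be violated, so the argument does not apply there, in agreement with~\cite{abs}. For the same reason it says nothing about Max-Cut. It would be interesting to know whether, for every $\beta>0$, the Goemans--Williamson ratio can be improved by some constant in time $2^{n^\beta}$.

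\begin{thebibliography}{99}\small
\bibitem{abs} S. Arora, B. Barak, D. Steurer. Subexponential algorithms for unique games and related problems. J. ACM, 2015.
\bibitem{brs} B. Barak, P. Raghavendra, D. Steurer. Rounding semidefinite programming hierarchies via global correlation. FOCS, 2011.
\bibitem{benes} V. E. Bene\v s. Mathematical Theory of Connecting Networks and Telephone Traffic. Academic Press, 1965.
\bibitem{bghsv} E. Ben-Sasson, O. Goldreich, P. Harsha, M. Sudan, S. Vadhan. Robust PCPs of proximity, shorter PCPs, and applications to coding. SIAM J. Comput., 2006.
\bibitem{bfis} M. Bentert, F. V. Fomin, T. Inamdar, S. Saurabh. Exponential-time approximation (schemes) for vertex-ordering problems. arXiv:2502.10909, 2025.
\bibitem{dgkr} I. Dinur, V. Guruswami, S. Khot, O. Regev. A new multilayered PCP and the hardness of hypergraph vertex cover. SIAM J. Comput., 2005.
\bibitem{dr} I. Dinur, O. Reingold. Assignment testers: towards a combinatorial proof of the PCP theorem. SIAM J. Comput., 2006.
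\bibitem{enss} G. Even, J. Naor, B. Schieber, M. Sudan. Approximating minimum feedback sets and multicuts in directed graphs. Algorithmica, 1998.
\bibitem{fk} U. Feige, J. Kilian. Two-prover protocols: low error at affordable rates. SIAM J. Comput., 2000.
\bibitem{ghmrc} V. Guruswami, J. H\aa stad, R. Manokaran, P. Raghavendra, M. Charikar. Beating the random ordering is hard: every ordering CSP is approximation resistant. SIAM J. Comput., 2011.
\bibitem{hastad} J. H\aa stad. Some optimal inapproximability results. J. ACM, 2001.
\bibitem{kl} T. C. Kwok, L. C. Lau. Finding small sparse cuts locally by random walk. arXiv preprint, 2012.
\bibitem{mt} P. Manurangsi, L. Trevisan. Mildly exponential time approximation algorithms for vertex cover, uniform sparsest cut and related problems. arXiv:1807.09898, 2018.
\bibitem{mr-ldt} D. Moshkovitz, R. Raz. Sub-constant error low degree test of almost-linear size. SIAM J. Comput., 2008.
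\bibitem{mr-pcp} D. Moshkovitz, R. Raz. Two-query PCP with subconstant error. J. ACM, 2010.
\bibitem{oai-dfvs} OpenAI. Constant-factor hardness of directed feedback vertex set. Preprint, github.com/openai/math, 2026.
\bibitem{oai-vc} OpenAI. The factor-two hardness threshold for Vertex Cover. Preprint, github.com/openai/math, 2026.
\bibitem{oai-ug} OpenAI. The Unique Games theorem. Preprint, github.com/openai/math, 2026.
\bibitem{ot} S. Oveis Gharan, L. Trevisan. Approximating the expansion profile and almost optimal local graph clustering. FOCS, 2012.
\bibitem{rt} P. Raghavendra, N. Tan. Approximating CSPs with global cardinality constraints using SDP hierarchies. SODA, 2012.
\bibitem{seymour} P. D. Seymour. Packing directed circuits fractionally. Combinatorica, 1995.
\bibitem{svensson} O. Svensson. Hardness of vertex deletion and project scheduling. Theory of Computing, 2013.
\bibitem{wit} H. S. Witsenhausen. On sequences of pairs of dependent random variables. SIAM J. Appl. Math., 1975.
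\end{thebibliography}

\end{document}
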